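# Exact Asymptotic Entanglement Cost of Two-Qubit Measurements and Gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how much entanglement two separated parties must spend to measure pairs of qubits in a partially entangled basis. For the measurements studied by Bandyopadhyay, Brassard, Kimmel and Wootters, we find the asymptotic cost per measurement exactly. It is an explicit integral depending only on the concurrence of the eigenstates, and it is also the cost of the corresponding controlled-phase gate. The upper bound comes from an interactive protocol built from free fermions. The lower bound comes from a maximum principle and holds for all separable operations. Whenever the eigenstates are partially entangled, the cost lies strictly between the entanglement production bound and one ebit. The formula also improves the lower bound on the cost of a single exact measurement, and it gives the asymptotic cost of every two-qubit gate with at most two nonzero canonical parameters.

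## I. Introduction

Alice and Bob each hold a qubit and wish to measure the pair in an entangled basis, using local operations and classical communication (LOCC). How much shared entanglement must they consume? Bandyopadhyay, Brassard, Kimmel and Wootters [1] studied this question for the measurement $M_a$ with eigenstates

$$
a|00\rangle+b|11\rangle,\quad b|00\rangle-a|11\rangle,\quad a|01\rangle+b|10\rangle,\quad b|01\rangle-a|10\rangle ,
$$

where $a\ge b\ge0$ and $a^2+b^2=1$. Their lower bound is the entanglement that the measurement can produce, and it remains valid when many copies are performed together. Their upper bound is that of Berry [2], who refined the protocols of Refs. [3, 4]. For small $b$ the two bounds are $1.9123\,b$ and $5.6418\,b$ ebits. For eigenstates carrying more than about $0.55$ ebits, they had no protocol cheaper than teleportation. The lower bound was extended to other two-qubit bases in Ref. [5].

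Two further lines of work concern the closely related controlled-phase gate. In the first, a single gate is implemented with one resource state, all of which is charged. A resource of Schmidt rank two must then be maximally entangled [6, 7], and Schmitt and Sutter [8] have recently obtained close upper and lower bounds for general resources. In the second, the cost is averaged over outcomes or over many gates. Wakakuwa, Soeda and Murao [9] showed that two-round protocols need a full ebit per gate, under a condition on the decay of the error, while four rounds do better at small angles. Protocols with average cost linear in the angle have also been applied to distributed simulation [10]. To our knowledge, the asymptotic cost has not been determined for any partially entangled $M_a$ or for the corresponding gate.

Here we determine it for every $a$. For the upper bound we design a protocol with quantum messages and then replace the messages by state merging [11], in the spirit of Touchette's quantum information cost [12]. For the lower bound we pass to an approximate matrix norm, as is done in communication complexity [13], and find its exact growth rate by potential theory.

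### 1. Statement of the problem

Logarithms are natural, so one ebit is $\ln2$. We write $\mathcal E$ for the entropy of entanglement and $X,Y,Z$ for the Pauli matrices. We put

$$
a=\cos\alpha,\qquad b=\sin\alpha,\qquad \mu=2ab=\sin2\alpha,\qquad U_\alpha=e^{i\alpha Z\otimes Z},
$$

with $0\le\alpha\le\pi/4$. Thus $\mu$ is the concurrence of the eigenstates of $M_a$. Every two-qubit controlled unitary is locally equivalent to some $U_\alpha$.

The *asymptotic cost* $E_C$ of a gate or measurement is the infimum of the rates $r$ at which $n$ parallel uses can be simulated by LOCC from a maximally entangled state of Schmidt rank at most $e^{rn}$. The error, measured in the diamond norm, must vanish as $n\to\infty$. For a measurement, both parties must learn the outcomes.

The *single-use cost* $C(M_a)$ is the quantity defined in Ref. [1]. A procedure must perform $M_a$ once and exactly. It is charged the entanglement of the pure resource states it draws, less the distillable entanglement it leaves behind, averaged over its branches for a completely mixed input. We take procedures to have finitely many steps and outcomes.

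Our main result is the following.

**Proposition 1.** For every $a$,

$$
E_C(M_a)=E_C(U_\alpha)=F(\mu),\qquad
F(\mu)=\int_0^1\operatorname{arsinh}\!\left(\frac{\mu u^2}{2\sqrt{1-u^2}}\right)\frac{du}{u^2}. \tag{1}
$$

Moreover, $C(M_a)\ge F(\mu)$.

The proof occupies the next subsection and Sections II and III.

We will repeatedly use the fact that borrowed entanglement is free. Suppose a block of $n$ uses can be simulated with vanishing error from $O(n)$ ebits, of which all but an amount $rn+o(n)$ is returned, with $r\ge0$. Run $k$ blocks in succession, reusing what is returned, and let $k$ grow slowly enough that the total error still vanishes. This shows that $E_C\le r$.

### 2. Measurements and gates

In general a measurement can be cheaper than the unitary that rotates its eigenbasis into the standard basis [1]. For $M_a$ the two costs coincide.

**Proposition 2.**

(i) $E_C(M_a)=E_C(U_\alpha)\le C(M_a)$.

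(ii) The gates $e^{i(\alpha X\otimes X+\beta Z\otimes Z)}$ and $U_\alpha\otimes U_\beta$ have the same asymptotic cost.

*Proof.* (i) The measurement $M_a$ consists of the gate $e^{i\alpha Y\otimes X}$, which is locally equivalent to $U_\alpha$, followed by a measurement in the standard basis [1]. Hence $E_C(M_a)\le E_C(U_\alpha)$.

Conversely, let $s,t=\pm1$ be the values of $Z$ on two data qubits. Alice coherently prepares a new qubit in the state $|Y=s\rangle$, Bob prepares one in $|X=t\rangle$, and they perform $M_a$ on the new pair. The outcome $(j,k)$ multiplies $|s,t\rangle$ by

$$
e^{i\alpha st}\,\langle j|Y=s\rangle\,\langle k|X=t\rangle .
$$

The last two factors have constant modulus, and their phases can be removed locally. So one use of $M_a$ implements $U_\alpha$, and $E_C(U_\alpha)\le E_C(M_a)$.

Now apply this construction to a single-use procedure. The data undergo a unitary, so the branch taken and the state left behind are independent of the data and uncorrelated with them. We may therefore compute their distribution for completely mixed data, in which case the measured pair is also completely mixed. Run $n$ copies, preparing the resource states by entanglement dilution [14] and distilling the leftovers. By the law of large numbers, the net rate approaches the average cost of the procedure. Hence $E_C(U_\alpha)\le C(M_a)$.

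(ii) The first gate is a product of gates locally equivalent to $U_\alpha$ and $U_\beta$, so it costs no more than the second. For the converse, let each party hold data qubits 1 and 2 and a qubit 3 that is half of the state $(|00\rangle+|11\rangle)/\sqrt2$. The operators $Z_1X_3$ and $Z_2Z_3$ anticommute, so a local unitary turns them into $X$ and $Z$ on a single qubit. Conjugate the first gate by this unitary on each side. Since $X\otimes X$ and $Z\otimes Z$ both fix the shared pair, the result applies $U_\alpha\otimes U_\beta$ to the data and returns the pair intact. ∎

## II. Upper bound

It is convenient to work with the gate

$$
W_\alpha=e^{i\alpha(Y\otimes X-X\otimes Y)},
$$

which fixes $|00\rangle$ and $|11\rangle$ and rotates the span of $|10\rangle$ and $|01\rangle$ by the angle $2\alpha$. It is locally equivalent to $e^{i\alpha(X\otimes X+Z\otimes Z)}$. By Proposition 2(ii), it suffices to prove $E_C(W_\alpha)\le2F(\mu)$.

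### 1. Fermionic protocols

Regard the two qubits as fermionic modes $e_A,e_B$ spanning $\mathbb C^2$. Then $W_\alpha$ is the operator induced on Fock space by the rotation $O$ of $\mathbb C^2$ through $2\alpha$.

For the moment we allow quantum messages. The wedge product identifies the Fock space $\mathcal F(A\oplus C\oplus B)$ with $\mathcal F(A)\otimes\mathcal F(C)\otimes\mathcal F(B)$. Under this identification, a mode transformation that respects the division between the parties is a product of local unitaries. Reassigning the modes $C$ to the other party amounts to sending an ordinary quantum system.

We describe a stage of a protocol by a *layout* $(H,D,Q,B)$, defined as follows.

- $H$ is a finite-dimensional space of modes.
- $D:\mathbb C^2\to H$ is an isometry that records where the two input modes now are.
- $Q$ is Hermitian with $Q^2=I-DD^\dagger$, so that $QD=0$. The modes with $Q=1$ are filled, and those with $Q=-1$ are empty.
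- Bob holds the subspace $B$, with projector $P$, and Alice holds $A=B^\perp$.

Let $K$ be the compression of $Q$ to $B$, and let $w=PD$. We associate with the layout the $2\times2$ matrix functions

$$
G(u)=w^\dagger(I-uK)^{-1}w,\qquad N(u)=I-u^2G(u),\qquad -1<u<1,
$$

and the number

$$
J(G)=\frac14\int_{-1}^1\ln\det N(u)\,\frac{du}{u^2}.
$$

Before the gate we have $H=\mathbb C^2$, $Q=0$, $D=I$ and $B=\operatorname{span}(e_B)$. After the gate, $D=O$. The corresponding functions are the constants

$$
G_{\rm in}=e_0e_0^\dagger,\qquad G_{\rm out}=e_1e_1^\dagger ,
$$

where $e_0=e_B$ and $e_1=O^\dagger e_B$ are unit vectors at angle $2\alpha$.

We need two properties of $G$.

*First, $G$ determines the layout up to local unitaries and an ancillary pure state.* Let the *core* be the smallest subspace that contains the range of $D$ and is invariant under $Q$ and $P$. Its orthogonal complement is also invariant, and $Q^2=I$ there, so the complement carries a shared pure state. The core is spanned by words in $Q$ and $P$ applied to the columns of $D$. Using $P^2=P$, $Q^2=I-DD^\dagger$ and $QD=0$, we can reduce every inner product of such vectors to a polynomial in the entries of the matrices $w^\dagger K^kw$. These matrices are the Taylor coefficients of $G$. Two cores with the same $G$ are therefore related by a unitary that intertwines $D$, $Q$ and $P$. Because it intertwines $P$, this unitary is local.

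*Second, for a completely mixed input the entropies of the two parties satisfy*

$$
S(A)-S(B)=2\ln2+2J(G). \tag{2}
$$

Indeed, the state is Gaussian with correlation matrix $(I+Q)/2$. Hence $S(B)=\operatorname{tr}\eta(K)$, and similarly for $A$ [15]. Here $\eta(x)$ is the binary entropy of $(1+x)/2$, and a comparison of power series gives

$$
\eta(x)=\ln2+\frac12\int_0^1\ln(1-u^2x^2)\,\frac{du}{u^2}. \tag{3}
$$

The matrix $\begin{pmatrix}0&D^\dagger\\D&Q\end{pmatrix}$ on $\mathbb C^2\oplus H$ is Hermitian and unitary. Its compressions to the complementary subspaces $A$ and $\mathbb C^2\oplus B$ thus have the same eigenvalues in $(-1,1)$, up to sign. It follows that $S(A)=\operatorname{tr}\eta(\hat K)$ with $\hat K=\begin{pmatrix}0&w^\dagger\\w&K\end{pmatrix}$. Finally, $\det(I-u\hat K)=\det(I-uK)\det N(u)$, and Eq. (2) follows from Eq. (3).

### 2. Which messages can be sent

Let $\mathcal G$ be the convex set of finite sums

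$$
G(u)=\sum_l\frac{H_l}{1-uz_l},\qquad H_l\succeq0,\quad -1<z_l<1,\quad G(\pm1)\preceq I,
$$

with $2\times2$ weights $H_l$. Each term is convex in $u$, so $0\preceq G(u)\preceq I$ on $[-1,1]$. We write $G\preceq G'$ when the inequality holds throughout this interval. In that case $J(G)\ge J(G')$.

The next proposition says that any increase in this order can be produced by one message from Alice to Bob. Its first step is a finite-dimensional, matrix-valued version of Ameur's interpolation theorem for Hilbert couples [16], which we prove directly.

**Proposition 3.** If $G\preceq G'$ in $\mathcal G$, there are two layouts with the same $H,D,Q$ and with nested subspaces $B\subseteq\tilde B$ whose functions are $G$ and $G'$.

*Proof.* Write $G=w^\dagger(I-uK)^{-1}w$, where $K=\bigoplus_l z_lI_2$ acts on a space $B$ and $w$ is the column of the matrices $H_l^{1/2}$. Represent $G'$ in the same way by $B',K',w'$. We claim that some $V:B\to B'$ satisfies

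$$
V^\dagger(I\pm K')V\preceq I\pm K,\qquad V^\dagger w'=w. \tag{4}
$$

Consider the triples $(Y_+,Y_-,y)$ for which some $V$ obeys $V^\dagger(I\pm K')V\preceq Y_\pm$ and $V^\dagger w'=y$. They form a convex set. The set is closed because $2V^\dagger V\preceq Y_++Y_-$. If Eq. (4) has no solution, a separating hyperplane gives $X_\pm\succeq0$ and $\Xi:\mathbb C^2\to B$ such that

$$
\inf_V\Big[\sum_\pm\operatorname{tr}X_\pm V^\dagger(I\pm K')V-2\operatorname{Re}\operatorname{tr}\Xi^\dagger V^\dagger w'\Big]
>\sum_\pm\operatorname{tr}X_\pm(I\pm K)-2\operatorname{Re}\operatorname{tr}\Xi^\dagger w .
$$

Adding a small multiple of $I$ to $X_\pm$ preserves the inequality, so we may assume $X_\pm\succ0$. Simultaneous diagonalization by congruence gives a basis $f_j$ of $B$, not necessarily orthogonal, and numbers $|u_j|<1$ with $X_\pm=\sum_j\frac12(1\mp u_j)f_jf_j^\dagger$. Write $\Xi=\sum_jf_j\zeta_j^\dagger$.

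The vectors $v_j=Vf_j$ can be chosen independently, so the left side of the inequality equals

$$
\sum_j\min_{v_j}\big[v_j^\dagger(I-u_jK')v_j-2\operatorname{Re}v_j^\dagger w'\zeta_j\big]=-\sum_j\zeta_j^\dagger G'(u_j)\zeta_j .
$$

The same minimization shows that the right side is at least $-\sum_j\zeta_j^\dagger G(u_j)\zeta_j$. This contradicts $G\preceq G'$ and proves the claim.

By Eq. (4), the operator $T=(I-V^\dagger V)^{1/2}$ exists and $-T^2\preceq K-V^\dagger K'V\preceq T^2$. Hence $K-V^\dagger K'V=TK''T$ for a Hermitian contraction $K''$. Put

$$
\tilde B=B'\oplus B,\qquad \tilde K=K'\oplus K'',\qquad \tilde w=w'\oplus0 .
$$

These data have the function $G'$. The isometry $v\mapsto Vv\oplus Tv$ embeds $B$ in $\tilde B$, and it pulls $\tilde K,\tilde w$ back to $K,w$.

Since $G'(\pm1)\preceq I$, taking Schur complements shows that $\hat K=\begin{pmatrix}0&\tilde w^\dagger\\\tilde w&\tilde K\end{pmatrix}$ is a contraction. It therefore has the Hermitian unitary dilation

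$$
\begin{pmatrix}\hat K&(I-\hat K^2)^{1/2}\\(I-\hat K^2)^{1/2}&-\hat K\end{pmatrix}.
$$

Separating the first copy of $\mathbb C^2$ from the rest, we can write this dilation as $\begin{pmatrix}0&D^\dagger\\D&Q\end{pmatrix}$. Unitarity gives $D^\dagger D=I$ and $Q^2=I-DD^\dagger$, as required. ∎

A *chain* is a finite sequence in $\mathcal G$ whose consecutive terms are comparable under $\preceq$. Its *length* is the sum of $|\Delta J|$ over its steps. Let $\ell(G,G')$ be the infimum of the lengths of chains from $G$ to $G'$. Concatenating chains shows that $\ell$ obeys the triangle inequality.

**Proposition 4.** $E_C(W_\alpha)\le\ell(G_{\rm in},G_{\rm out})$.

*Proof.* Fix a chain. For each step, Proposition 3 gives a layout before a message and a layout after it. Bob is the sender when $G$ decreases.

Let the parties share at the outset a pure state $\varphi_{\rm in}$ consisting of the ancillary parts of all the "before" layouts. At each step they use local unitaries to bring their current core into the required form, adjoin the appropriate ancillary part, and send the message. They then set aside the ancillary part of the "after" layout. The parts set aside make up a pure state $\varphi_{\rm out}$. By adding idle local modes, we may assume that the numbers of filled modes and of empty modes are both even.

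The whole protocol is a single mode transformation. It acts as $O$ on the input modes and maps the modes of $\varphi_{\rm in}$ to those of $\varphi_{\rm out}$. Since $\varphi_{\rm in}$ and $\varphi_{\rm out}$ have even particle number, no signs arise in reordering. Every two-qubit input $\psi$ therefore undergoes the exact transformation

$$
\psi\otimes\varphi_{\rm in}\ \longmapsto\ W_\alpha\psi\otimes\varphi_{\rm out}.
$$

Let $s_j$ be the entropy of the $j$th message conditioned on the receiver's system, for a completely mixed input. Appendix A uses state merging to show that

$$
E_C(W_\alpha)\le\mathcal E(\varphi_{\rm in})-\mathcal E(\varphi_{\rm out})+\sum_js_j. \tag{5}
$$

Now $s_j$ is the change in the receiver's entropy. With $\bar S=[S(A)+S(B)]/2$, Eq. (2) gives $s_j=\Delta\bar S+|\Delta J|$ for a message in either direction. The total change of $\bar S$ is $\mathcal E(\varphi_{\rm out})-\mathcal E(\varphi_{\rm in})$. So the right side of Eq. (5) equals the length of the chain. ∎

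### 3. A short chain

For each fixed $u$, a chain traces a path of positive matrices $N(u)$ from $I-u^2G_{\rm in}$ to $I-u^2G_{\rm out}$. We will follow the geodesic between these two matrices for all $u$ at once, by alternating small messages in the two directions.

**Proposition 5.** $\ell(G_{\rm in},G_{\rm out})\le2F(\mu)$.

*Proof.* We begin with a local estimate. Fix $0<\lambda<1$, and let $G,G'\in\mathcal G$ both be bounded by $\lambda^2I$. Put

$$
N=I-u^2G,\qquad \Delta=N^{-1/2}(G'-G)N^{-1/2},
$$

and suppose that $\delta=\max_u\|\Delta(u)\|<1$. We claim that

$$
\ell(G,G')\le\frac1{4(1-\delta)}\int_{-1}^1\|\Delta(u)\|_1\,du. \tag{6}
$$

Let $T_0=N^{1/2}\Delta_+N^{1/2}$, where $\Delta_+$ is the positive part of $\Delta$. Then $T_0$ is continuous, $T_0\succeq0$, $T_0\succeq G'-G$, and

$$
\operatorname{tr}N^{-1}\big[2T_0-(G'-G)\big]=\|\Delta\|_1 .
$$

The functions $1/(1-uz)$ with $-1<z<1$ span a dense subspace of $C[-1,1]$, because their derivatives at $z=0$ give all monomials. For any $\epsilon>0$ there is therefore a finite sum $T=\sum_lT_l/(1-uz_l)$, with Hermitian $T_l$, such that $T_0\preceq T\preceq T_0+\epsilon I$. Let $\Theta=\gamma\sum_lI/(1-uz_l)$, with $\gamma>0$ small enough that $\Theta\preceq\epsilon I$. Define

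$$
L_j=G+\Theta+\frac jm(G'-G),\qquad j=0,\dots,m .
$$

For small $\epsilon$ and large $m$, both $L_j$ and $L_j+T/m$ belong to $\mathcal G$. Indeed, $\Theta$ keeps their weights positive, and they are bounded by $I$. We obtain the chain

$$
G\preceq L_0\preceq L_0+T/m\succeq L_1\preceq L_1+T/m\succeq\cdots\succeq L_m\succeq G'.
$$

For $L\preceq L'$, concavity of $\ln\det$ gives

$$
J(L)-J(L')\le\frac14\int_{-1}^1\operatorname{tr}\big[(I-u^2L')^{-1}(L'-L)\big]\,du .
$$

Every member $L$ of the chain satisfies $I-u^2L\succeq[1-\delta-O(\epsilon+1/m)]N$. The positive differences between consecutive members add up to $2T-(G'-G)+2\Theta$. Summing over the steps and letting $m\to\infty$ and then $\epsilon\to0$ proves Eq. (6).

Next we construct the path. Let $N_i=I-\lambda^2u^2e_ie_i^\dagger$ for $i=0,1$. For $0<\tau<1$, let $N_\tau$ be the weighted geometric mean [17]

$$
N_\tau=N_0^{1/2}\big(N_0^{-1/2}N_1N_0^{-1/2}\big)^\tau N_0^{1/2}
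=\int_0^1\big[(1-p)N_0^{-1}+pN_1^{-1}\big]^{-1}d\nu_\tau(p).
$$

Here $d\nu_\tau=\pi^{-1}\sin(\pi\tau)\,p^{\tau-1}(1-p)^{-\tau}dp$ is a probability measure. The second equality reduces to a beta integral after simultaneous diagonalization.

With $E_p=(1-p)e_0e_0^\dagger+pe_1e_1^\dagger$, the integrand equals $I-u^2G^{(p)}(u)$, where

$$
G^{(p)}(u)=\lambda^2E_p\big[I-\lambda^2u^2(I-E_p)\big]^{-1}.
$$

An eigenvalue $e\in[0,1]$ of $E_p$ contributes two terms to $G^{(p)}$, with nonnegative weights and with $z=\pm\lambda\sqrt{1-e}$. Their sum is at most $\lambda^2$. So $G^{(p)}\in\mathcal G$ and $G^{(p)}\preceq\lambda^2I$. Approximating the integral by Riemann sums, we find that $N_\tau=I-u^2G_\tau$, where $G_\tau$ is a uniform limit of elements of $\mathcal G$ bounded by $\lambda^2I$.

The matrices $N_0$ and $N_1$ have equal determinants, and a direct calculation gives

$$
\operatorname{tr}N_0^{-1}N_1=2+\frac{\mu^2(\lambda u)^4}{1-(\lambda u)^2}.
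$$

Hence the eigenvalues of $N_0^{-1}N_1$ are $e^{\pm d(\lambda u)}$, where

$$
d(u)=2\operatorname{arsinh}\frac{\mu u^2}{2\sqrt{1-u^2}}. \tag{7}
$$

Divide the path into $k$ equal parts. The eigenvalues of $N_\tau^{-1}N_{\tau+1/k}$ are $e^{\pm d(\lambda u)/k}$. On each part we therefore have $\delta=O(1/k)$ and $\|\Delta(u)\|_1=2u^{-2}\sinh[d(\lambda u)/k]$. The right side of Eq. (6) is continuous under uniform convergence, so for fixed $k$ we may replace the intermediate points $G_{j/k}$ by approximants in $\mathcal G$ at an arbitrarily small loss. Summing Eq. (6) over the parts and letting $k\to\infty$ gives

$$
\ell(\lambda^2G_{\rm in},\lambda^2G_{\rm out})\le\int_0^1d(\lambda u)\,\frac{du}{u^2}\le2F(\mu).
$$

Finally, $G_{\rm in}$ and $\lambda^2G_{\rm in}$ are comparable, and their values of $J$ approach each other as $\lambda\to1$ by monotone convergence. The same holds for $G_{\rm out}$. ∎

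Propositions 2, 4 and 5 together give $E_C(U_\alpha)\le F(\mu)$.

## III. Lower bound

We now show that no protocol does better, whether or not it uses fermions. For $z\in\{\pm1\}^n$, put

$$
f(z)=e^{i\alpha\sum_jz_j}.
$$

The gate $U_\alpha^{\otimes n}$ multiplies $|s,t\rangle$ by $f(st)$, where the product $st$ is taken componentwise. We expand functions on the cube as $g=\sum_S\hat g(S)\chi_S$, with $\chi_S(z)=\prod_{j\in S}z_j$, and write $\|\hat g\|_1=\sum_S|\hat g(S)|$.

### 1. Reduction to an approximation problem

**Proposition 6.** Suppose a separable operation, using a resource of Schmidt rank $R$, simulates $U_\alpha^{\otimes n}$ within $\epsilon$ in the diamond norm. Then some function $g$ satisfies $\max_z|g(z)-f(z)|\le\epsilon$ and $\|\hat g\|_1\le\sqrt R$.

*Proof.* The simulated channel $\mathcal N$ has Kraus operators $L_m$ of operator Schmidt rank at most $R$. So the $2^n\times2^n$ matrices $k_m(s,t)=\langle s,t|L_m|s,t\rangle$ have rank at most $R$. Trace preservation gives $\sum_m|k_m(s,t)|^2\le1$ for every $(s,t)$.

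Let $o$ be the input in which all signs are $+1$, and define

$$
\tilde g(s,t)=e^{i\alpha n}\langle s,t|\,\mathcal N\big(|s,t\rangle\langle o|\big)\,|o\rangle=e^{i\alpha n}\sum_mk_m(s,t)\overline{k_m(o)} .
$$

The error bound implies $|\tilde g(s,t)-f(st)|\le\epsilon$. By the Cauchy–Schwarz inequality, the trace norm of the matrix $\tilde g$ is at most

$$
\sqrt R\sum_m|k_m(o)|\,\|k_m\|_2\le2^n\sqrt R .
$$

Let $g(z)$ be the average of $\tilde g(s,sz)$ over $s$. Then $g$ is within $\epsilon$ of $f$. The numbers $2^n\hat g(S)$ are the diagonal entries of $\tilde g$ in the orthonormal basis $2^{-n/2}\chi_S$, so their moduli sum to at most its trace norm. ∎

### 2. Solution of the approximation problem

**Proposition 7.** Fix $\alpha$ and $0\le\epsilon<1$. If $\max_z|g(z)-f(z)|\le\epsilon$, then

$$
2\ln\|\hat g\|_1\ge nF(\mu)-O(\sqrt n).
$$

*Proof.* The case $\mu=0$ is immediate. For $\mu=1$, every Fourier coefficient of $f$ has modulus $2^{-n/2}$. Averaging $g\bar f$ over the cube then gives $1-\epsilon\le2^{-n/2}\|\hat g\|_1$, which suffices because $F(1)=\ln2$. Assume from now on that $0<\mu<1$.

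*An entire function.* Following the usual symmetrization method [18], define

$$
P(x)=\sum_S\hat g(S)x^{|S|}=\sum_zg(z)\prod_j\frac{1+xz_j}2 .
$$

The second expression shows that

$$
|P(x)-(a+ibx)^n|\le\epsilon\left(\frac{|1+x|+|1-x|}2\right)^n .
$$

Put $p(\sigma)=e^{n\sigma/2}P(-ie^{-\sigma})$. For $\sigma=\xi+iy$, write

$$
c=\cosh\xi,\qquad r=|\cosh\sigma|,\qquad L=\ln(c+r).
$$

In these variables we have

$$
\big|p(\sigma)-(ae^{\sigma/2}+be^{-\sigma/2})^n\big|\le\epsilon\,e^{nL/2},\qquad |p(\sigma)|\le2e^{nL/2}. \tag{8}
$$

The second bound follows in the same way as the first, from $|g|\le2$. On the imaginary axis we also have $|p|\le\|\hat g\|_1$.

*A comparison function.* We work in the strip $|y|<\pi/2$. There, $1-\mu/\cosh\sigma$ is holomorphic and has exactly two zeros. Both are simple, and they are the endpoints of the slit

$$
\Sigma=\{iy:\cos y\ge\mu\}.
$$

So $q(\sigma)=\sqrt{1-\mu/\cosh\sigma}$ has a holomorphic branch off $\Sigma$ that is positive for $\sigma>0$. On both sides of the slit, $q\,d\sigma$ is imaginary. Consequently

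$$
V(\sigma)=F(\mu)+\operatorname{Re}\int_\Sigma^\sigma q(\sigma')\,d\sigma'
$$

does not depend on the path or on its starting point in $\Sigma$. It is continuous on the strip, harmonic off $\Sigma$, and equal to $F(\mu)$ on $\Sigma$.

Let $\sigma_0=\ln(a/b)$, so that $\cosh\sigma_0=1/\mu$. Appendix B proves the identity

$$
F(\mu)=\ln\frac2\mu-\int_0^{\sigma_0}\sqrt{1-\frac\mu{\cosh\sigma}}\;d\sigma . \tag{9}
$$

It says that $V(\sigma_0)=L(\sigma_0)$.

We claim that $V$ and $L$ agree to first order along the whole curve

$$
\Gamma=\Big\{\sigma:\ \frac{c+r}{\cos y}=\frac2\mu\Big\}.
$$

For fixed $y$, the ratio $(c+r)/\cos y$ is even in $\xi$ and increases strictly with $|\xi|$, from $1+1/\cos y$ to infinity. Its gradient vanishes only at the origin. Thus $\Gamma$ is a smooth closed curve through $\sigma_0$. It meets the imaginary axis where $\cos y=\mu/(2-\mu)<\mu$, so it encloses $\Sigma$.

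Using $r^2=\sinh^2\xi+\cos^2y=c^2-\sin^2y$, we compute

$$
\tilde q:=\partial_\xi L-i\,\partial_yL=\frac{\sinh\xi}r+i\,\frac{\sin y\cos y}{r(c+r)},
\qquad
1-\tilde q^{\,2}=\frac{2\cos y}{(c+r)\cosh\sigma}.
$$

On $\Gamma$, therefore, $\tilde q^{\,2}=q^2\ne0$. Both $\tilde q$ and $q$ are positive at $\sigma_0$, so $\tilde q=q$ on all of $\Gamma$. Since $q=\partial_\xi V-i\,\partial_yV$, the gradients of $V$ and $L$ coincide on $\Gamma$. Their values coincide at $\sigma_0$, and the claim follows.

*The maximum principle.* Put $\delta=F(\mu)-(2/n)\ln\|\hat g\|_1$. We may assume $\delta>0$. The function

$$
v=\frac2n\ln|p|-V
$$

is subharmonic in the region between $\Sigma$ and $\Gamma$. It is at most $-\delta$ on $\Sigma$, and by Eq. (8) it is at most $(2/n)\ln2$ on $\Gamma$. Let $\omega$ be the harmonic function in this region that equals $1$ on $\Sigma$ and $0$ on $\Gamma$. Then

$$
v\le\frac2n\ln2-\delta\,\omega. \tag{10}
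$$

We evaluate this inequality at $\sigma_1=\sigma_0-\kappa/\sqrt n$. On the real axis,

$$
e^L-(ae^{\sigma/2}+be^{-\sigma/2})^2=(be^{\sigma/2}-ae^{-\sigma/2})^2,
$$

which vanishes to second order at $\sigma_0$. For a sufficiently small constant $\kappa>0$, it follows that

$$
(ae^{\sigma_1/2}+be^{-\sigma_1/2})^n\ge\tfrac12(1+\epsilon)\,e^{nL(\sigma_1)/2}.
$$

Equation (8) then gives $|p(\sigma_1)|\ge\frac12(1-\epsilon)e^{nL(\sigma_1)/2}$. Since $V-L$ and its derivative vanish at $\sigma_0$, we obtain $v(\sigma_1)\ge-O(1/n)$.

On the other hand, the real axis is normal to $\Gamma$ at $\sigma_0$, so Hopf's boundary lemma gives $\omega(\sigma_1)\ge c_1/\sqrt n$ for a constant $c_1>0$. Equation (10) now forces $\delta=O(1/\sqrt n)$. ∎

Propositions 6 and 7 show that $\ln R\ge nF(\mu)-O(\sqrt n)$ for any fixed error below $1$. This completes the proof of Proposition 1. It also shows that separable operations offer no saving over LOCC.

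## IV. Comparison with the earlier bounds

In our notation, the lower bound of Ref. [1] is

$$
B(\alpha)=\max_\beta\big[\eta(\cos2\beta)-\eta(\cos(2\beta-2\alpha))\big].
$$

This is also the entanglement production capacity of the gate [1, 19]. The exact cost improves on both this bound and the teleportation bound throughout the nontrivial range.

**Proposition 8.** If $0<\mu<1$, then $B(\alpha)<F(\mu)<\ln2$.

*Proof.* The function $F$ is strictly increasing and $F(1)=\ln2$, which gives the second inequality.

For the first, set $\lambda=1$ in the matrices $N_0,N_1$ of Section II. Let $v$ be the real unit vector with $v\cdot e_0=\cos2\beta$ and $v\cdot e_1=\cos(2\beta-2\alpha)$, for a maximizing $\beta$. Equations (3) and (7) give

$$
B(\alpha)=\frac12\int_0^1\ln\frac{v^\dagger N_0v}{v^\dagger N_1v}\,\frac{du}{u^2}\le\frac12\int_0^1d(u)\,\frac{du}{u^2}=F(\mu).
$$

Equality would require $v$ to be an eigenvector of $N_1^{-1}N_0$ for every $u$. In a basis where $e_0$ and $e_1$ are $(a,\pm b)$, the matrix $N_0+N_1$ is diagonal and $N_0-N_1$ is off-diagonal. The eigenvector equation then implies

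$$
(1-u^2a^2)v_1^2=(1-u^2b^2)v_2^2 .
$$

This cannot hold for all $u$ unless $a=b$. ∎

Thus the lower bound on the single-use cost $C(M_a)$ is raised for every partially entangled basis. Asymptotically, every such basis can be measured more cheaply than by teleportation.

For weakly entangled eigenstates, Eq. (11) below gives $F(\mu)=\pi\mu/4+O(\mu^2)$. This is about $2.266\,b$ ebits, between the earlier bounds of $1.9123\,b$ and $5.6418\,b$.

## V. Gates with two angles

Every two-qubit gate is locally equivalent to a product of $XX$, $YY$ and $ZZ$ rotations [20]. Our method gives the exact cost whenever one of the three angles is zero.

**Proposition 9.** For $0\le\alpha,\beta\le\pi/4$,

$$
E_C\big(e^{i(\alpha X\otimes X+\beta Z\otimes Z)}\big)=F(\sin2\alpha)+F(\sin2\beta).
$$

*Proof.* By Proposition 2(ii) we may consider $U_\alpha\otimes U_\beta$ instead. The upper bound then follows from Proposition 1.

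For the lower bound, let $f_\alpha$ be the function $f$ of Section III. Let $\Lambda_\alpha$ be the least value of $\|\hat g\|_1$ among functions uniformly within $1/2$ of $f_\alpha$. This set of functions is disjoint from the convex set $\{\|\hat g\|_1\le\Lambda_\alpha/2\}$. Separating the two gives a linear functional $\psi_\alpha$, of norm one with respect to the uniform norm, such that

$$
\operatorname{Re}\psi_\alpha(f_\alpha)-\tfrac12\ge\tfrac12\Lambda_\alpha\max_S|\psi_\alpha(\chi_S)| .
$$

In particular, $|\psi_\alpha(f_\alpha)|\ge1/2$ and $|\psi_\alpha(\chi_S)|\le2/\Lambda_\alpha$ for all $S$. Define $\psi_\beta$ likewise. If $g$ is within $1/8$ of $f_\alpha\otimes f_\beta$, then

$$
\frac18\le|(\psi_\alpha\otimes\psi_\beta)(g)|\le\frac{4\|\hat g\|_1}{\Lambda_\alpha\Lambda_\beta}.
$$

The proof of Proposition 6 applies equally to $(U_\alpha\otimes U_\beta)^{\otimes n}$, so $\sqrt R\ge\Lambda_\alpha\Lambda_\beta/32$. Proposition 7 finishes the proof. ∎

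In particular, the partial iSWAP gate $W_\alpha$ costs exactly $2F(\sin2\alpha)$.

## VI. Discussion

Reference [1] showed that a measurement can cost more than the entanglement of its eigenstates. For $M_a$ we now know the asymptotic cost exactly, and it exceeds even the entanglement that the measurement can produce. The proof of Proposition 8 suggests why. The production bound probes the matrices $N_0(u)$ and $N_1(u)$ with one fixed vector, whereas a protocol must pay for their largest ratio at each $u$ separately.

We have not determined the single-use cost $C(M_a)$. Our protocol acts on many copies and has a small error, so for a single exact measurement we obtain only the improved lower bound $C(M_a)\ge F(\mu)$. Whether equality holds is open.

It would also be interesting to know how quickly the optimal rate is approached as the number of rounds grows, and to find the cost of gates with three nonzero angles. The latter involve an interaction between the fermions and so appear to need a different construction.

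## Appendix A: From quantum messages to LOCC

We prove Eq. (5). The main point is that the simulation must work for every input, while $s_j$ refers to the completely mixed one.

*Dependence on the input.* Define the *mirror protocol* by replacing $Q$ with $-Q$ throughout, keeping the same mode transformations and messages. It also implements $W_\alpha$ exactly. Since $\eta$ is even, its shared states have the same entanglement, and its entropies for a completely mixed input are unchanged.

Let $s_j(\rho)$ and $\bar s_j(\rho)$ be the conditional entropies of message $j$ in the two protocols when the input is an arbitrary two-qubit state $\rho$. We claim that

$$
s_j(\rho)+\bar s_j(\rho)\le2s_j. \tag{A1}
$$

The argument is of the kind used to prove extremality of Gaussian states [21]. Let $\omega^\rho$ be the state at this stage of the protocol, and let $\omega^0$ be the state for a completely mixed input. Note that $\omega^\rho\preceq4\omega^0$. For the receiver's modes $B$, taken before or after the message, define

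$$
\tilde S_B=-\operatorname{tr}\omega^\rho_B\ln\omega^0_B .
$$

Monotonicity of relative entropy under discarding the message $C$ gives $s_j(\rho)\le\tilde S_{CB}-\tilde S_B$.

Let $(I+\Upsilon)/2$ be the one-body correlation matrix of $\rho$. That of $\omega^\rho$ is then $(I+Q+D\Upsilon D^\dagger)/2$. The state $\omega^0_B$ is a product over the eigenmodes $v$ of the compression of $Q$ to $B$. If their eigenvalues are $k_v$, it follows that

$$
\tilde S_B=S(\omega^0_B)-\sum_{|k_v|<1}\big(v^\dagger D\Upsilon D^\dagger v\big)\operatorname{artanh}k_v .
$$

Modes with $k_v=\pm1$ are orthogonal to the range of $D$ and contribute nothing. The sum changes sign in the mirror protocol. Adding the bounds for the two protocols proves Eq. (A1).

*Coding.* We combine three published results, as in Ref. [22]. Below, $H_{\max}^\epsilon$ is the smooth conditional max-entropy.

1. One-shot state merging [23, Theorem 5.2]. For any state of $CB$, the system $C$ can be transferred to the holder of $B$ by LOCC, with error $\epsilon$ on a purification. The net entanglement cost is at most $H_{\max}^{\epsilon^2/13}(C|B)+O(\ln(1/\epsilon))$. The amount borrowed is $O(\ln\dim C+\ln(1/\epsilon))$.
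2. Asymptotic equipartition [24]. For $n$ copies of a state and $\epsilon$ inverse polynomial in $n$, we have $H_{\max}^\epsilon(C^n|B^n)\le nS(C|B)+O(\sqrt{n\ln n})$. The bound is uniform over states of fixed dimension.
3. Postselection [25]. For permutation-covariant channels on $n$ systems of dimension $d$, the diamond distance is at most $(n+1)^{d^2-1}$ times the trace-norm distance on a purification of a fixed state $\int\rho^{\otimes n}d\rho$.

We also use the fact that $H^\epsilon_{\max}$ of a mixture of $L$ states exceeds its largest value on the components by at most $\ln L$. To see this, smooth each component separately and use the subadditivity of $\operatorname{tr}\sqrt{\,\cdot\,}$ in the definition of $H_{\max}$.

Take $2n$ input pairs. Run the original protocol on the first $n$ and the mirror protocol on the rest. Suppose first that the input is the purified state of item 3. By Carathéodory's theorem, its marginal is a mixture of polynomially many states $\rho^{\otimes2n}$. Item 2 and Eq. (A1) then bound the smooth max-entropy of the combined $j$th message by $2ns_j+o(n)$.

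Replace each combined message by the merging protocol for the ideal state at that stage, with error $n^{-16}$. The number of messages is fixed, so the total error is $O(n^{-16})$.

Now let the parties apply a shared random permutation to the input pairs and undo it at the end. This makes the simulation covariant. It does not increase the error on the chosen input, because a permutation only changes its purification. By item 3 with $d=4$, the error in the diamond norm is $O(1/n)$.

Finally, the parties prepare the initial shared states by dilution and convert the final ones to ebits by concentration [14]. They use $O(n)$ ebits in all, and their net consumption per gate tends to the right side of Eq. (5). Since borrowed entanglement is free, Eq. (5) follows.

## Appendix B: Two formulas for $F$

We prove Eq. (9). At $\mu=1$ the inverse hyperbolic sine in Eq. (1) equals $-\frac12\ln(1-u^2)$. Hence

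$$
F(1)=\sum_{k\ge1}\frac1{2k(2k-1)}=\ln2 .
$$

The right side of Eq. (9) also tends to $\ln2$ as $\mu\to1$. It remains to compare derivatives for $0<\mu<1$.

Differentiating Eq. (1) gives the elliptic integral

$$
F'(\mu)=\int_0^1\frac{du}{\sqrt{4-4u^2+\mu^2u^4}} .
$$

Substitute $u^2=(1-t^2)/(1-\mu t)$ with $\mu\le t\le1$. The quantity $\phi=2t-\mu(1+t^2)$ is positive on this interval, and

$$
4-4u^2+\mu^2u^4=\frac{\phi^2}{(1-\mu t)^2},\qquad \frac{d(u^2)}{dt}=-\frac{\phi}{(1-\mu t)^2}.
$$

Therefore

$$
F'(\mu)=\frac12\int_\mu^1\frac{dt}{\sqrt{(1-t^2)(1-\mu t)}}. \tag{11}
$$

Now differentiate the right side of Eq. (9). Since $d\sigma_0/d\mu=-1/(\mu\sqrt{1-\mu^2})$, the boundary term cancels the derivative of $\ln(2/\mu)$. What remains is

$$
\frac12\int_0^{\sigma_0}\frac{d\sigma}{\cosh\sigma\sqrt{1-\mu/\cosh\sigma}} ,
$$

and the substitution $t=1/\cosh\sigma$ turns this into Eq. (11).
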